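# The Chromatic Number of Random Regular Graphs beyond the Replica Symmetry Breaking Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the chromatic number of the random $d$-regular graph for every sufficiently large $d$. For all large $q$, the graph is $q$-colorable with high probability exactly when $d$ is below the explicit threshold
$$d_q=\lceil(2q-1)\log q-1+o_q(1)\rceil$$
predicted by survey propagation. This proves a conjecture of Zdeborová and Krzakala for large $q$. Previous existence results stopped at the replica symmetry breaking threshold $(2q-1)\log q-2\log2+o_q(1)$.

The proof has three components.

1. We plant a fixed point of warning propagation and show that the planted graph has relative entropy $o(n)$ from a uniform one whenever the predicted complexity is positive.
2. We amplify a subexponential probability of colorability to probability $1-o(1)$, at a fixed integer degree.
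3. We show by an arithmetic argument that the complexity never vanishes at an integer degree, so no borderline case remains.

## 1 Introduction

Let $\mathcal G_{n,d}$ be the uniformly random simple $d$-regular graph on $[n]$. The degree is fixed, and $n\to\infty$ with $dn$ even. We write *w.h.p.* for "with probability $1-o(1)$".

**Colorings of random regular graphs.** Frieze and Łuczak [FŁ92] found the asymptotics of $\chi(\mathcal G_{n,d})$ for large $d$. The second moment method then narrowed it to two values [AM04, AN05, KPW10]. The best previous bounds, due to Coja-Oghlan, Efthymiou and Hetterich [CEH16], say that w.h.p.
$$
\chi(\mathcal G_{n,d})\ \begin{cases}\le q&\text{if } d\le(2q-1)\log q-2\log2-o_q(1),\\ >q&\text{if } d\ge(2q-1)\log q-1+o_q(1).\end{cases}\tag{1}
$$
The gap has length about $0.386$ and contains an integer for a positive proportion of all $q$. At those degrees the chromatic number was unknown.

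**Replica symmetry and its breakdown.** The first bound in (1) marks a phase transition. Chen, Wang and Zhang [CWZ26] recently charted the replica-symmetric phase of $\mathcal G_{n,d}$. They proved zero-freeness and gave deterministic counting algorithms for
$$d<d_{\rm RSB}(q)=(2q-1)\log q-2\log2+o_q(1).$$
They also showed that for $d>d_{\rm RSB}(q)$ the number of colorings is exponentially smaller than its mean. A second moment argument for colorings therefore cannot pass $d_{\rm RSB}(q)$.

**The survey propagation prediction.** The cavity method predicts what lies beyond by counting clusters of colorings [KPW04, ZK07]. For $s\in[0,1]$ put
$$
Z_k(s)=\sum_{j=1}^q(-1)^{j-1}\binom qj\Big(1-\frac{js}q\Big)^k,\qquad
\Sigma_{d,q}(s)=\log Z_d(s)-\frac d2\log\Big(1-\frac{s^2}q\Big),
$$
and let
$$d_q=\min\Big\{d\ge3:\ \min_{s\in[0,1]}\Sigma_{d,q}(s)<0\Big\}.$$
Zdeborová and Krzakala [ZK07] predicted that $q$-colorings exist precisely when $d<d_q$. Ayre, Coja-Oghlan and Greenhill [ACG22] proved non-colorability for $d\ge d_q$. This leaves the following question.

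> *Do colorings survive replica symmetry breaking, all the way up to $d_q$?*

### 1.1 Our Results

**Theorem 1.1 (Colorability threshold).** There is $q_0$ such that for all $q\ge q_0$ and $d\ge3$,
$$
\lim_{n\to\infty}\Pr[\mathcal G_{n,d}\text{ is }q\text{-colorable}]=\begin{cases}1&\text{if }d<d_q,\\0&\text{if }d\ge d_q.\end{cases}
$$
Moreover, $d_q=\lceil(2q-1)\log q-1+o_q(1)\rceil$.

**Corollary 1.2 (Chromatic number).** For every sufficiently large $d$, w.h.p. $\chi(\mathcal G_{n,d})=\min\{q:d<d_q\}$.

**Corollary 1.3 (A colorable phase without replica symmetry).** Fix $\eta>0$ and let $q$ be large. If the integer $d$ satisfies
$$(2q-1)\log q-2\log2+\eta\le d\le(2q-1)\log q-1-\eta,$$
then $\mathcal G_{n,d}$ is $q$-colorable w.h.p., and its uniform coloring is not replica symmetric in the sense of [CWZ26].

The second assertion combines colorability with the phase characterization in [CWZ26].

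Theorem 1.1 comes from two results. Let $G^\theta$ be the $d$-regular configuration model with each edge deleted independently with probability $\theta$. Loops are ignored when coloring multigraphs. A *triple constraint* requires three distinct vertices not all to have the same color.

We say that $(d,q)$ has *slack* if there is $\varepsilon\in(0,1/3)$ with the following property. For all small $\theta>0$, with probability at least $e^{-o(n)}$, some proper $q$-coloring of $G^\theta$ satisfies $\mathrm{Poisson}(\varepsilon n)$ uniformly random triple constraints.

**Theorem 1.4 (Positive complexity gives slack).** Let $q$ be large and $0\le(2q-1)\log q-d\le2$. If the value $\Sigma$ of $\Sigma_{d,q}$ at the fixed point of Lemma 3.1 is positive, then $(d,q)$ has slack.

**Theorem 1.5 (Amplification).** Let $q$ be large and $d\le2q\log q$. If $(d,q)$ has slack, then $\mathcal G_{n,d}$ is $q$-colorable w.h.p.

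### 1.2 Related Work

**One-step replica symmetry breaking.** Ding, Sly and Sun proved the corresponding predictions for regular NAE-SAT, independent sets in random regular graphs, and random $k$-SAT [DSS16a, DSS16b, DSS22]. They apply the second moment method to frozen configurations. We use the same kind of objects, but need only a coarse second moment bound. That bound follows the overlap analysis of [AN05, CV16, CEH16].

Panchenko recently proved the Mézard–Parisi formula for $K$-SAT and even diluted $p$-spin models [Pan26]. Achlioptas and Vorobyev proved the survey propagation upper bound for every $k$ in random $k$-SAT [AV26]. Neither result concerns colorings.

**Planted models.** Pinning and the cavity method for posteriors come from [CKPZ18, CP19], and are central in [CWZ26]. The link between clusters and reconstruction on trees is due to Mézard and Montanari [MM06].

**Concentration of thresholds.** Carenini [Car26] proved that the random $k$-SAT threshold exists. The alternative proof in [Ope26] uses concentration of a capped last satisfiable time, and we use such a time too. Our container algorithm is adapted from Campos and Samotij [CS24]. Inserting two vertices into random edges is the two-root coupling used in [CP19, CWZ26].

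## 2 Technical Overview and Organization

### 2.1 Planting Warnings

We assign to each vertex a *star* of incoming warnings drawn from the survey propagation fixed point (Section 3). We then match half-edges consistently with the warnings (Section 4). The resulting graph is colorable after deleting $o(n)$ edges. To transfer this to a uniform graph, we show that the planted graph reveals nothing about a typical star.

The posterior marginals solve a fixed-point equation on the tree. A first moment bound shows that two posterior samples are nearly orthogonal or nearly identical (Section 5). In each case the tree recursion contracts (Section 6). In the first case the posterior is uninformative. In the second it has zero entropy, which contradicts $\Sigma>0$.

### 2.2 Amplification at a Fixed Degree

A regular graph leaves no room for sprinkling edges, so we measure robustness by the number $T$ of triple constraints that the graph survives (Section 7). A container argument shows that a random new vertex rarely destroys all solutions, unless a few triples would do so anyway. This gives an exponential upper tail for $T$ on $G^\theta$.

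To restore the deleted edges, we obtain a larger regular graph by inserting vertices into edges of a smaller one. Each insertion pays for deleted edges and costs only $O(1)$ units of $T$.

### 2.3 Preliminaries

**Notation.** The integer $q$ is sufficiently large. We put
$$L=\log q,\qquad \gamma=(2q-1)L-d,\qquad D=d-1,\qquad \omega=L^{-1/2},\qquad \delta=q^{-3/2}.$$
In Sections 3–6 and the appendix we assume $\gamma\in[0,2]$. Then
$$2(q-1)L\le d\le2qL,\qquad q\Big(L+\frac d2\log(1-1/q)\Big)=\frac\gamma2+o_q(1).\tag2$$

The symbol $o(1)$ refers to $n\to\infty$ and $o_q(1)$ to $q\to\infty$. Constants in $O(\cdot)$ are absolute. Constants $C$ may depend on $q$ and $d$, and constants $C_\theta$ also on $\theta$ and $\varepsilon$.

We write $H$ for Shannon entropy and $\mathsf h^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$. The function $\mathsf h$ is a metric. Its square is jointly convex and subadditive over products.

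**Known results.** We use the following.

* **(F1)** [ACG22, Theorem 1.1] If $q\ge3$ and $d\ge d_q$, then $\chi(\mathcal G_{n,d})>q$ w.h.p.
* **(F2)** [CEH16] The first bound in (1).
* **(F3)** [Bol80] The configuration model is simple with probability bounded away from zero, and is then distributed as $\mathcal G_{n,d}$.
* **(F4)** *Pinning* [CKPZ18, CP19, CWZ26]. Let $\mu$ be any law on $\Omega^n$, with $\Omega$ fixed and finite. Reveal a sample at a uniformly random set whose size is uniform in $\{0,\dots,\lceil\log n\rceil\}$. For fixed $k$, the conditional law of $k$ random coordinates is then within expected total variation $o(1)$ of the product of its marginals.
* **(F5)** *Entropy inequalities.* Let $\operatorname{Ent}f=\mathbb E f\log f-\mathbb Ef\log\mathbb Ef$. If $f>0$ is a function of independent blocks and $g_i>0$ does not depend on block $i$, then [BLM13]
$$\operatorname{Ent}f\le\sum_i\mathbb E[f\log(f/g_i)-f+g_i].$$
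If $f>0$ is a function of a uniform permutation of $N$ points and $f'$ is its value after a uniform transposition, then [GQ03, BT06]
$$\operatorname{Ent}f\le O(N)\,\mathbb E[(f-f')(\log f-\log f')].$$

## 3 The Survey Propagation Fixed Point

A *message* is a color, called a *warning*, or the symbol $*$. For a tuple $m$ of messages, let $A(m)$ be the set of colors that do not occur in it. Put $\operatorname{wp}(m)=c$ if $A(m)=\{c\}$, and $\operatorname{wp}(m)=*$ if $|A(m)|\ge2$.

For $s\in[0,1]$, let $\mathbf w$ be the law that gives mass $w=s/q$ to each color and $w_*=1-s$ to $*$. Then $Z_k(s)$ is the probability that $A(m)\neq\emptyset$ for $m\sim\mathbf w^{\otimes k}$.

**Lemma 3.1.** There is $s\in[1-1/q,1]$ such that, if $m\sim\mathbf w^{\otimes D}$ is conditioned on $A(m)\ne\emptyset$, then $\operatorname{wp}(m)\sim\mathbf w$. With $z=Z_D(s)$ and $\Sigma=\Sigma_{d,q}(s)$,
$$w_*=\frac{1+o_q(1)}{2q},\qquad z=\frac{1+o_q(1)}q,\qquad \Sigma=\frac{\gamma-1+o_q(1)}{2q}.$$

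*Proof.* For $s$ in this interval, $|k-d|\le2$ and $j\le3$, we have $(1-jw)^k=(1+o_q(1))q^{-2j}$. The Bonferroni inequalities give
$$Z_k=q(1-w)^k\Big(1-\frac{1+o_q(1)}{2q}\Big),\qquad \Pr[|A|\ge2]=\frac{1+o_q(1)}{2q^2}.$$
So the continuous map $s\mapsto\Pr[|A|=1\mid A\ne\emptyset]$ sends the interval to itself and has a fixed point. Expanding the logarithms,
$$\Sigma=L-\frac d{2q}-\frac d{4q^2}-\frac1{2q}+\frac{o_q(1)}q,$$
which is the stated value. ∎

We fix this $s$ from now on.

**Lemma 3.2 (No borderline degree).** $\Sigma\ne0$.

*Proof.* Put $u=1/w$ and $\nabla f(u)=f(u)-f(u-1)$. By inclusion–exclusion,
$$u^Dz=u^D-\nabla^qu^D,\qquad u^D\Pr[A=\{c\}]=N(u):=\nabla^{q-1}(u-1)^D.$$
The $k$-th difference of an integer polynomial has all coefficients divisible by $k!$. The fixed-point equation $\Pr[A=\{c\}]=wz$ reads
$$u^D=\nabla^qu^D+uN(u).$$
The right side has degree less than $D$, so $u$ is an algebraic integer.

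We have $Z_d=z(1-qw^2)$. So $\Sigma=0$ would give $z^2=(1-qw^2)^{D-1}$, that is,
$$N(u)^2=(u^2-q)^{D-1}.$$
Reduce modulo a prime ideal above a prime divisor of $q-1$. Then $N(u)\equiv0$, and the fixed-point equation gives $u\equiv0$. The last display becomes $0\equiv\pm1$, a contradiction. ∎

**Stars.** A *star* $Y$ is a $d$-tuple of incoming messages with $A(Y)\neq\emptyset$. Let $\nu$ be $\mathbf w^{\otimes d}$ conditioned on this event. The *list* of $Y$ is $A(Y)$ and its *value* is $\operatorname{wp}(Y)$. A star is *free* if its value is $*$, which has probability $(1+o_q(1))/(2q)$. Otherwise it is *frozen*.

The *label* of half-edge $j$ is the pair $(o,i)=(\operatorname{wp}(Y_{-j}),Y_j)$ of outgoing and incoming messages. By Lemma 3.1 it has law
$$p(o,i)=\frac{\mathbf w(o)\mathbf w(i)\,\mathbf 1\{o,i\text{ are not the same color}\}}{1-qw^2}.$$
This law is invariant under the *reversal* $(o,i)\mapsto(i,o)$. Given the label $(o,i)$, the tuple $Y_{-j}$ has law $\mathbf w^{\otimes D}$ conditioned on $\operatorname{wp}=o$, whatever $i$ is. The terms involving $\log\mathbf w$ cancel in the following difference, so
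$$H(\nu)-\tfrac d2H(p)=\Sigma.\tag3$$

## 4 The Planted Warning Model

Assume $\Sigma>0$ and fix small $\theta,\varepsilon>0$.

We first define a law $\tau$ on triples of values. With probability $3\nu(\text{free})$, put $*$ in a random position and two random distinct colors elsewhere. Otherwise take three random distinct colors. Each marginal of $\tau$ is the law of the value of a star.

**Definition (Planted model).** Give the vertices independent stars $Y=(Y_v)$ with law $\nu$. During the time interval $[0,1]$, edges arrive at rate $(1-\theta)dn/2$ and triples at rate $\varepsilon n$.

* For an edge, draw $y\sim p$. Join a uniform unmatched half-edge with label $y$ to another with the reversed label.
* For a triple, draw three values from $\tau$. Choose distinct uniform vertices with these values.

The observation $\mathcal O$ consists of the edges and triples with their arrival times. We write $\mathbb P$ for this model. In the *null model* $\mathbb P_0$, arrivals are uniform pairs of unmatched half-edges and uniform triples.

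With probability $1-n^{-10}$, the frequencies of values, and of labels among unmatched half-edges, stay within $n^{-1/4}$ of their means throughout. We ignore the other runs, in which an impossible choice is replaced by the null rule. Relative to the null model, an arriving edge $hh'$ then has density
$$(1+o(1))\,\mathbf 1\{y_{h'}\text{ is the reversal of }y_h\}/p(y_h).\tag4$$
An arriving triple has density asymptotic to $\tau$ divided by the product of its marginals.

Local statistics of the graph obey the law of large numbers. In the limiting tree, each half-edge is matched with probability $1-\theta$, and the neighboring star is drawn from $\nu$ given the reversed label.

**Lemma 4.1.** Adjacent vertices have disjoint lists unless both are free. W.h.p., after deleting $o(n)$ edges, there is a proper coloring that satisfies all triples.

*Proof.* Let $u$ be frozen to $c$, with a neighbor $v$. If $u$ sends $c$, then $c\notin A(Y_v)$. If $u$ sends $*$, then $v$ must send a warning $b\ne c$, and $v$ is frozen to $b$. This proves the first claim.

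Give frozen vertices their values, which satisfies the triples. It remains to color the graph of edges between free vertices with intersecting lists.

In the tree, a child reached by the label $(*,*)$ has a list of some size $k\ge2$, uniform given $k$. Let $n_*$ be the number of its children that send $*$. Since $k^2\le2k(k-1)$,
$$\mathbb E[k^2n_*]\le\frac{Dw_*\cdot2q^2(1-2w)^{D-1}}{zw_*}=O(L).$$
Uniform lists of sizes $k,k'$ intersect with probability at most $kk'/q$. So the expected number of paths of length $R$ from the root in this graph is at most $C\,O(L/q)^R\to0$. Hence all but $o(n)$ free vertices lie in tree components, which can be colored from lists of size at least two. Delete the edges at the remaining free vertices. ∎

### 4.1 The Cavity Equation

An *experiment* about a finite random variable is a law of posterior vectors whose mean is the prior. An experiment $\mathfrak E$ about a label defines laws $P_y(d\mu)=\mu(y)\mathfrak E(d\mu)/p(y)$. To *observe $y$ through $\mathfrak E$* is to sample from $P_y$. Similarly, an experiment $\mathfrak U$ about a star defines laws $U_Y$.

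Given $(\mathfrak E,\mathfrak U)$, draw a star $Y\sim\nu$ and make the following independent observations.

* For each $j\le d$, with probability $1-\theta$, observe the reversed label of half-edge $j$ through $\mathfrak E$.
* $\mathrm{Poisson}(3\varepsilon)$ times, complete $\operatorname{wp}(Y)$ to a triple with law $\tau$. Draw stars with the two new values and observe them through $\mathfrak U$.

Let $\mathcal V(\mathfrak E,\mathfrak U)$ be the law of the posterior of $Y$. Let $\mathcal T(\mathfrak E,\mathfrak U)$ be the law of the posterior of the label of half-edge $d$ when observation $j=d$ is omitted. Both maps are weakly continuous, jointly with $(\theta,\varepsilon)$.

A *fixed point* satisfies $\mathcal T(\mathfrak E,\mathfrak U)=\mathfrak E$ and $\mathcal V(\mathfrak E,\mathfrak U)=\mathfrak U$. It is *trivial* if both experiments are point masses.

In the planted model, pin the stars of a random set of vertices as in (F4). Let $\mu$ be the posterior of $Y$ given $\mathcal O$ and the pins. Let $\mathfrak U_n$ be the empirical law of its marginals on stars. Let $\mathfrak E_n$ be the empirical law of its marginals on labels of unmatched half-edges.

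**Lemma 4.2.** Every subsequential limit in law of $(\mathfrak E_n,\mathfrak U_n)$ is almost surely a fixed point.

*Proof.* The limiting means are $p$ and $\nu$, because the empirical frequencies concentrate.

Given the stars, the numbers of edges of each label type are independent Poisson variables with means of order $n$. Given these numbers, the matching is uniform. The triples form a Poisson process. Shifting such counts by $O(1)$, or changing intensities by a factor $1+O(1/n)$, costs $o(1)$ in total variation.

Up to this error, we can therefore generate the model in two steps. First draw the planted model on $n-1$ vertices. Then add vertex $n$ with an independent star. Each of its half-edges is joined, with probability $1-\theta$, to a uniform unmatched half-edge with the reversed label. It also receives $\mathrm{Poisson}(3\varepsilon)$ triples.

Let $\mathcal X^-$ be the pair of empirical laws before this addition and $\mathcal X$ the pair after it. The vertices attached to $n$ have bounded density with respect to uniform ones. By (F4), their stars and that of one further random vertex are asymptotically independent under the old posterior. With (4), this has two consequences.

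First, the marginal of the further vertex changes by $o(1)$, so $\mathcal X-\mathcal X^-\to0$ weakly in probability. Second, given the old observation, the posterior of $Y_n$ has law $\mathcal V(\mathcal X^-)+o(1)$. The posterior at an unmatched half-edge of $n$ has law $\mathcal T(\mathcal X^-)+o(1)$.

By exchangeability, for continuous $F$ and $\varphi$,
$$\mathbb E\Big[F(\mathcal X)\int\varphi\,d\mathfrak U_n\Big]=\mathbb E\Big[F(\mathcal X)\int\varphi\,d\mathcal V(\mathcal X)\Big]+o(1).$$
Take $F$ to be the difference of the two integrals. Then $F=0$ almost surely in the limit. The same argument applies to $\mathfrak E_n$. ∎

### 4.2 Proof of Theorem 1.4

Given a star, let $\sigma$ be a uniform element of its list. Define the *overlap* of $\mathfrak U$ by
$$X_{ab}=q\int\mu(\sigma=a)\,\mu(\sigma=b)\,\mathfrak U(d\mu).$$
This matrix is doubly stochastic and positive semidefinite.

**Proposition 4.3.** If $\theta,\varepsilon$ are small enough, the limits in Lemma 4.2 almost surely satisfy:

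1. $\int H(\mu)\,\mathfrak U(d\mu)\ge\Sigma/2$;
2. either $\sum_{a,b}(X_{ab}-1/q)^2\le\omega$, or $X_{cc}\ge1-\omega$ for every $c$.

**Proposition 4.4.** If $\theta,\varepsilon$ are small enough, every fixed point with these two properties is trivial.

Here "small enough" means that both are below a constant depending only on $q$ and $d$. The proofs are in Sections 5 and 6.

*Proof of Theorem 1.4.* By the two propositions and (F4), the labels of two random unmatched half-edges are asymptotically independent of $\mathcal O$, with law $p\otimes p$. Likewise, the stars of three random vertices are asymptotically independent of $\mathcal O$, with law $\nu^{\otimes3}$.

The same holds for the observation up to any earlier time $t$. Indeed, take two random half-edges unmatched at time $t$. The event that they remain unmatched has probability bounded below. It is asymptotically independent of the stars, the past and the chosen pair, since all label classes are depleted at the same rate. Conditional on this event they are a random pair unmatched at time $1$.

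Averaging (4) and its analogue for triples over the posterior, the next arrival has bounded density with respect to the null rule, and this density tends to $1$ in probability. The ignored runs contribute $o(1)$, because every density is at most polynomial in $n$. The chain rule gives
$$\mathrm D_{\rm KL}\big(\mathbb P(\mathcal O\in\cdot)\,\|\,\mathbb P_0\big)=o(n).$$

An event with $\mathbb P$-probability $1-o(1)$ therefore has $\mathbb P_0$-probability at least $e^{-o(n)}$. Apply this to the event of Lemma 4.1, together with the edge count being $(1-\theta+o(1))dn/2$. Now retain a uniform subset of $\mathrm{Bin}(dn/2,1-2\theta)$ edges. This produces $G^{2\theta}$, and it removes the $o(n)$ offending edges with probability $e^{-o(n)}$. Since $\varepsilon$ can be kept fixed as $\theta\to0$, the pair $(d,q)$ has slack. ∎

## 5 The Overlap Dichotomy

We prove Proposition 4.3. We take $\theta,\varepsilon$ so small that errors tending to zero with them are absorbed into $o_q(1)/q$.

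**Step 1: Entropy.** By (3), (4) and the law of large numbers, w.h.p.
$$\mathbb P(Y,\mathcal O)\le\mathbb P_0(\mathcal O)\,e^{-n(\Sigma-C\varepsilon-o(1))}.\tag5$$
By Markov's inequality, w.h.p. $\mathbb P(\mathcal O)\ge e^{-o(n)}\mathbb P_0(\mathcal O)$. Also, w.h.p. the pinned stars have conditional probability at least $e^{-o(n)}$ given $\mathcal O$. Hence $\mu(Y)\le e^{-n(\Sigma-C\varepsilon-o(1))}$ w.h.p. So $H(\mu)\ge n\Sigma/2$ w.h.p., and subadditivity of entropy gives property 1.

**Step 2: A coloring nearly determines the warnings.** Choose $\sigma_v$ uniformly from $A(Y_v)$, independently over $v$. W.h.p. its color classes have size $n/q+o(n)$. By Lemma 4.1, only edges labeled $(*,*)$ can be monochromatic. Each such edge is monochromatic with probability $1/q$, so w.h.p. there are at most $\delta n$ monochromatic edges.

*Mark* every free vertex. At a frozen vertex, mark every half-edge that carries the only incoming warning of its color. The message sent by $v$ along a half-edge is $*$ if $v$ or that half-edge is marked, and is $\sigma_v$ otherwise. So $Y$ is determined by $\sigma$, $\mathcal O$, the marks, and the incoming messages at unmatched half-edges.

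Guess the marks at $v$ by pretending that each neighbor $u$ with $\sigma_u\neq\sigma_v$ sends the warning $\sigma_u$. Let $K_v$ be the number of colors other than $\sigma_v$ with at most one true warning at $v$. Let $n_*$ be the number of incoming $*$ messages.

Suppose all half-edges of $v$ are matched. The guess is then correct unless some neighbor sending $*$ has one of these $K_v$ colors. By color symmetry this has conditional probability at most $K_vn_*/(q-1)$. A wrong guess affects at most $2K_v+2$ marks.

The law $\nu$ is at most twice the average over $c$ of the law of $d$ independent messages conditioned to avoid $c$. Under that law, any other color has at most one warning with probability $O(L/q^2)$, and any two have this property with probability $O(L^2/q^4)$. The same estimates hold given that one specified message is $*$, and $dw_*=O(L)$. Thus $\mathbb E[K_v^2n_*]=O(L^2/q)$. So w.h.p. at most $\delta n$ marks are guessed wrongly.

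Call $(Y,\sigma,\mathcal O)$ *typical* if it has the high-probability properties above, and typical numbers of edges and free vertices. Given $(\sigma,\mathcal O)$, at most $e^{n\,o_q(1)/q}$ choices of $Y$ are typical. Also $\mathbb P(\sigma\mid Y)\le2^{-\#\text{free}}$. With (5) and Lemma 3.1, we obtain
$$\sum_{Y\text{ typical}}\mathbb P(Y,\sigma,\mathcal O)\le\mathbb P_0(\mathcal O)\exp\Big(-\frac n{2q}\big(\gamma-1+\log2-o_q(1)\big)\Big).\tag6$$

**Step 3: A first moment bound.** Let $\rho$ be a law on a set of size at most $q^2$. Let a symmetric set of forbidden pairs have $\rho\otimes\rho$-measure $\pi\le1/2$. Under $\mathbb P_0$, with a typical edge count, consider maps on $[n]$ with empirical law $\rho+o(1)$ and at most $2\delta n$ forbidden edges. Their expected number is at most
$$\exp\Big(n\Big[H(\rho)+\frac d2\log(1-\pi)+\frac{o_q(1)}q\Big]\Big).\tag7$$

Indeed, choosing the exceptional edges costs $e^{O(n\delta\log(d/\delta))}$. In a uniform ordering of the half-edges, the types are independent samples from the empirical law, conditioned on their total counts. That conditioning has probability at least $n^{-C}$.

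**Step 4: Two replicas.** Let $\sigma,\sigma'$ come from two independent samples of $\mu$. Each has the planted law jointly with $\mathcal O$. By (F4), the matrix with entries $\frac qn|\{v:\sigma_v=a,\sigma'_v=b\}|$ is within $o(1)$ of the overlap of $\mathfrak U_n$.

First we exclude intermediate entries. Let $J$ be a class of $\sigma'$, and let $y$ be the distribution of $\sigma$ on $J$. Apply (7) to the pair $(\sigma,\mathbf 1_J)$. Its entropy is at most $L+(H(y)+1)/q$, and $\pi=1/q+(1-\|y\|^2)/q^2$. By (2) and (6), the probability that $\sigma$ is typical and such a set $J$ exists is at most
$$\exp\Big(\frac nq\big[O(1)+H(y)-L(1-\|y\|^2)\big]\Big).$$

Every law $y'$ on $[q]$ satisfies
$$H(y')\le\log2+L(1-\max y')\le\log2+L(1-\|y'\|^2).$$
Apply this to $y$ conditioned off a coordinate $a$. It gives
$$H(y)-L(1-\|y\|^2)\le2\log2-Ly_a(1-y_a).$$
Hence the limiting overlap $X$ has no entry in $(\omega,1-\omega)$.

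Next, pinning multiplies the joint law of the replicas by at most $e^{o(n)}$ on an event of high probability. Without pins, that law is $\mathbb P(\sigma,\mathcal O)\mathbb P(\sigma',\mathcal O)/\mathbb P(\mathcal O)$. Use (6) twice, the lower bound on $\mathbb P(\mathcal O)$ from Step 1, and (7) for the pair $(\sigma,\sigma')$. Summing over the polynomially many overlaps shows that the limit satisfies
$$F(X):=q\Big[H(X/q)+\frac d2\log\Big(1-\frac2q+\frac{\|X\|_{\rm F}^2}{q^2}\Big)\Big]\ge\gamma-1+\log2-o_q(1)\ge\gamma-\frac12.$$

By Lemma A.1, either $\sum(X_{ab}-1/q)^2\le\omega$, or every row has an entry at least $1-\omega$. Since $X_{ab}^2\le X_{aa}X_{bb}$ and the rows sum to one, such an entry lies on the diagonal. This proves property 2. ∎

## 6 Fixed Points of the Tree Recursion

### 6.1 Two Contractions

Consider an experiment about one message with prior $\mathbf w$. Let $\eta$ be its posterior vector, and put
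$$\xi=\eta-\mathbf w,\qquad \alpha=\mathbb E\sum_o\frac{\xi(o)^2}{\mathbf w(o)},\qquad f_c=\mathbb E\,\eta(c)(1-\eta(c)).$$
Its *update* is the following experiment about $\operatorname{wp}(m)$. Draw $m\sim\mathbf w^{\otimes D}$ conditioned on $A(m)\ne\emptyset$, and observe each coordinate. Primes denote quantities for the update.

**Lemma 6.1 (Little information).** If $q\,\mathbb E\eta(c)^2\le L^{-1/5}$ for every color $c$ and $\alpha\le q^{0.6}$, then $\alpha'\le q^{-1/3}\alpha$.

*Proof.* Take independent copies $\eta_1,\dots,\eta_D$. Let $N_o$ be the probability that $\operatorname{wp}(m)=o$ under $\bigotimes_j\eta_j$, and let $Z=\sum_oN_o$. Then $\mathbb EN_o=z\mathbf w(o)$, and Bayes' rule gives
$$\alpha'=\mathbb E\Big[\frac Zz\sum_o\frac{(N_o/Z-\mathbf w(o))^2}{\mathbf w(o)}\Big]\le\frac2{z^2}\sum_o\frac{\operatorname{Var}N_o}{\mathbf w(o)}+2q\Pr[Z<z/2].\tag8$$

Let $A'$ be the set of colors absent from coordinates $2,\dots,D$. Conditional on the $\eta_j$,
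$$N_c=\Pr[A'=\{c\}](1-\eta_1(c))+\sum_{b\ne c}\Pr[A'=\{b,c\}]\,\eta_1(b),$$
$$N_*=\Pr[|A'|\ge2]-\sum_b\Pr[b\in A',\,|A'|=2]\,\eta_1(b).$$
For $|B|\le2$, the hypothesis gives
$$\mathbb E\Pr[A'\supseteq B]^2=\big(\mathbb E(1-\eta(B))^2\big)^{D-1}\le q^{-4|B|+o_q(1)}.$$
Also $\sum_c\mathbb E\xi(c)^2\le\alpha/q$. The Efron–Stein and Cauchy–Schwarz inequalities now give
$$\sum_c\operatorname{Var}N_c\le q^{-4+o_q(1)}\alpha,\qquad\operatorname{Var}N_*\le q^{-5+o_q(1)}\alpha.$$
So the first term in (8) is at most $q^{-1+o_q(1)}\alpha$.

For the second term, put $S=\sum_c\prod_j(1-\eta_j(c))$. Given the $\eta_j$, the events that two colors are absent are negatively correlated. The second moment inequality thus gives $Z\ge S/(1+S)$. Since $\mathbb ES=(1+o_q(1))z$, the event $Z<z/2$ forces $S<0.6\,\mathbb ES$.

Let $\Gamma_{bc}=\mathbb E\xi(b)\xi(c)/(1-w)^2$. Then
$$|\Gamma_{bc}|\le\frac{o_q(1)}q,\qquad\sum_{b,c}\Gamma_{bc}=\frac{\mathbb E\xi(*)^2}{(1-w)^2}\le\frac\alpha q,\qquad\sum_{b,c}\Gamma_{bc}^2\le(\operatorname{tr}\Gamma)^2\le\frac{4\alpha^2}{q^2}.$$
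Using $(1+\Gamma_{bc})^D-1\le D\Gamma_{bc}+q^{o_q(1)}D^2\Gamma_{bc}^2$, we get
$$\frac{\operatorname{Var}S}{(\mathbb ES)^2}=\frac1{q^2}\sum_{b,c}\big((1+\Gamma_{bc})^D-1\big)\le q^{-2+o_q(1)}(\alpha+\alpha^2).$$
Chebyshev's inequality finishes the proof. ∎

**Lemma 6.2 (Almost full information).** If $f_c\le2\omega/q$ for every $c$, then $\sum_cf'_c\le q^{-1/2}\sum_cf_c$.

*Proof.* Draw an estimate $\hat m_j$ from the posterior of each coordinate. Under the unconditioned prior, the events $\{m_j=c\ne\hat m_j\}$ and $\{\hat m_j=c\ne m_j\}$ each have probability $f_c$. Let $\hat T_c$ be the number of estimates equal to $c$. Decode the unique minimizer of $\hat T$, or $*$ if there is a tie.

An error implies that there are colors $b\ne c$ such that:

* $c\in A(m)$ and $\hat T_b\le\hat T_c$;
* some coordinate has $m_j=b\ne\hat m_j$ or $\hat m_j=c\ne m_j$.

If $A(m)=\{c\}$, this is immediate. If $|A(m)|\ge2$, take for $c$ the absent color with the largest $\hat T_c$, and for $b$ another absent color.

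Put $W_j=\mathbf 1\{m_j\ne c\}\,20^{\mathbf 1\{\hat m_j=c\}-\mathbf 1\{\hat m_j=b\}}$. The first condition implies $\prod_jW_j\ge1$. Moreover,
$$\mathbb EW_j\le1-w+20f_c-0.95(w-f_b)\le1-1.9/q.$$
So the error probability is at most
$$\frac1z\sum_{b\ne c}20D(f_b+f_c)(1-1.9/q)^{D-1}=O(Lq^{-0.8})\sum_cf_c.$$
Finally, $\sum_cf_c'$ is at most the error probability of posterior sampling, which is at most twice that of any decoder. ∎

### 6.2 Proof of Proposition 4.4

Let $(\mathfrak E,\mathfrak U)$ be a fixed point. The laws $Q_o=P_{(o,*)}$ define an experiment about a message, with quantity $\alpha$ as above. Put
$$\beta=\frac1q\sum_c\sum_{o\ne c}\mathbf w(o)\,\mathsf h^2(P_{(o,*)},P_{(o,c)}),\qquad\zeta=\max_{Y,Y'}\mathsf h^2(U_Y,U_{Y'}).$$
Thus $\beta$ measures how much the observation depends on the incoming message.

We will use that $\sqrt\alpha$ is $C$-Lipschitz in the laws $(Q_o)$ with respect to $\mathsf h$. To see this, let $v_o$ be the square roots of their densities and $V=\sum_o\mathbf w(o)v_o^2$. Then $\sqrt\alpha$ is the $L^2$ norm of the vector $\big(\sqrt{\mathbf w(o)}(v_o^2-V)/\sqrt V\big)_o$. This vector is homogeneous of degree one in $v$ and smooth away from zero.

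**Step 1: Three inequalities.** We have $\mathsf h^2(P_y,P_{y'})\le C(\alpha+\beta)$ for all labels. For any two stars, the observations coming from triples differ by at most $C\varepsilon\zeta$ in $\mathsf h^2$. Subadditivity gives
$$\zeta\le C(\alpha+\beta)+C\varepsilon\zeta.\tag9$$

Next change the incoming message at half-edge $d$ from $*$ to $c$, keeping the outgoing message. We may keep the other incoming messages $m\in([q]\cup\{*\})^D$ fixed, because their conditional law does not change.

The message sent along half-edge $j$ changes only if $A(m_{-j})=\{b,c\}$ for some color $b$. It then changes from $*$ to $b$, and necessarily $m_j\ne b$. Convexity and subadditivity give
$$\beta\le\frac{Dq(1-2w)^{D-1}}z\,\beta+C\varepsilon\zeta\le\frac\beta2+C\varepsilon\zeta.\tag{10}$$

Finally, in the recursion for $Q_o$, replace each $P_{(m_j,i)}$ by $Q_{m_j}$. Also replace the triple observations by samples from a fixed law $U_Y$. This changes the laws by at most $C(\beta+\varepsilon\zeta)$ in $\mathsf h^2$. What remains is the update of $Q$ with some observations erased, and erasure cannot increase $\alpha$. Hence
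$$\sqrt\alpha\le\sqrt{\alpha'}+C\sqrt{\beta+\varepsilon\zeta}.\tag{11}$$

**Step 2: The case $\theta=\varepsilon=0$.** By (10), $\beta=0$. So $Q$ equals its own update.

The observations at a star split into those on half-edges $1,\dots,D$ and the one on half-edge $d$. They give posteriors $\eta,\tilde\eta$ for the outgoing and incoming messages at half-edge $d$. Put $\langle\eta,\tilde\eta\rangle=\sum_c\eta(c)\tilde\eta(c)$. Their joint law is the product law weighted by $(1-\langle\eta,\tilde\eta\rangle)/(1-qw^2)$.

The event $\sigma=c$ contains the event that the outgoing message is $c$, and the difference has probability $O(q^{-2})$. With $\eta,\tilde\eta$ independent, it follows that
$$X_{cc}=\frac q{1-qw^2}\,\mathbb E\frac{\eta(c)^2(1-\tilde\eta(c))^2}{1-\langle\eta,\tilde\eta\rangle}+O(1/q).$$
The integrand is at most $\eta(c)$. Given $\eta$, both $\tilde\eta(c)$ and $\langle\eta,\tilde\eta\rangle$ have mean at most $1/q$. By Markov's inequality, both are at most $q^{-1/2}$ except with probability $2q^{-1/2}$. Therefore
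$$X_{cc}=q\,\mathbb E\eta(c)^2+O(q^{-1/2}).$$

In the first case of property 2, we have $X_{cc}\le1/q+\sqrt\omega$ and $\operatorname{tr}X\le1+\sqrt{q\omega}$. So Lemma 6.1 applies, $\alpha=0$, and the fixed point is trivial.

In the second case, Lemma 6.2 applies and every $f_c$ vanishes. The observations then determine the star, contradicting property 1.

**Step 3: Small $\theta,\varepsilon$.** Suppose there are nontrivial fixed points with properties 1 and 2 along a sequence $(\theta,\varepsilon)\to0$. By compactness and Step 2, they converge to the trivial one. So Lemma 6.1 eventually applies to $Q$.

For small $\varepsilon$, (9) and (10) give $\beta+\varepsilon\zeta\le C\varepsilon\alpha$. Then (11) gives
$$\sqrt\alpha\le(q^{-1/6}+C\sqrt\varepsilon)\sqrt\alpha.$$
So $\alpha=\beta=\zeta=0$, a contradiction. ∎

## 7 Amplification at a Fixed Degree

In this section we assume only that $q$ is large and $d\le2qL$.

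### 7.1 Blocking a New Vertex

Let $S$ be any set of colorings of a finite set containing $V$. Fix a law $\pi$ on $V\times V$ with uniform marginals, and two sets $B,B'$ of at most six vertices each.

A *test* consists of $d$ independent pairs $(b_i,c_i)\sim\pi$, called *sites*, and $\mathrm{Poisson}(1)$ further sites of which only $b_i$ is used. The test *blocks* $S$ if there are no $\sigma\in S$ and distinct colors $x,y$ with
$$x\notin\sigma(B\cup\{b_i\}),\qquad y\notin\sigma(B'\cup\{c_1,\dots,c_d\}).$$
Let $\mathsf b(S)$ be the probability of blocking.

**Lemma 7.1.** There is $K_0(q,d)$ such that the following holds for $K\ge K_0$. If $\mathsf b(S)\ge K^{-4}$, then with probability at least $0.9$ every $\sigma\in S$ is constant on one of $K$ independent uniform elements of $V^3$.

*Proof.* **Step 1: Sampling.** Sample $N=K^{10}$ sites from $\pi$, and draw the test from this sample. The resulting blocking probability has mean $\mathsf b(S)+O(d^2/N)$. By Efron–Stein it has variance at most $C/N$. So, with probability tending to one as $K\to\infty$, it is at least $K^{-4}/2$. Fix such a sample.

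We generate the $3K$ vertices of the triples as random endpoints of random sampled sites. This gives the correct overall law up to $O(K^2/N)$.

A coloring assigns a value in $[q]^2$ to each site. Add a site $0$ whose value is the coloring of $B\cup B'$. Let $\mathcal W$ be the set of site–value pairs, and regard colorings as subsets of $\mathcal W$. Put
$$M=K^{1/3},\qquad\kappa=M/N,\qquad\ell=\lceil\log K\rceil.$$
Let $\Xi\subseteq\mathcal W$ contain each element independently with probability $\kappa$.

**Step 2: Containers.** Fix $\sigma\in S$. Start with the down-closed family $\mathcal F$ of all subsets of members of $S$. Call $E\in\mathcal F$ *costly* if $|E|\le\ell$ and
$$\Pr[\Xi\cup E\in\mathcal F]<\Big(1-\frac1{2\ell}\Big)\Pr[\Xi\in\mathcal F].$$
While there is a costly set, take the first such $E$ in a fixed order.

* If $E\subseteq\sigma$, record $E$ and replace $\mathcal F$ by $\{E':E'\cup E\in\mathcal F\}$.
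* Otherwise, remove all supersets of $E$ from $\mathcal F$.

The family shrinks, stays down-closed and always contains $\sigma$. Since $\Pr[\Xi\in\mathcal F]\ge\Pr[\Xi=\emptyset]\ge e^{-CM}$, at most $CM\ell$ sets are recorded. Their union determines the whole run. So there are at most $\exp(CM\log^3K)$ possible final families.

Fix a final family $\mathcal F$. A *conflict* is a minimal nonmember of size between $2$ and $\ell$. We claim that, for every nonempty $E$,
$$\sum_{E'}\kappa^{|E'|}\le2,\tag{12}$$
where $E'$ ranges over nonempty sets disjoint from $E$ such that $E\cup E'$ is a conflict.

For such $E'$, the sets $E'$ and $E\cup E'\setminus\{e\}$ for $e\in E'$ are members of $\mathcal F$, and none is costly. There are at most $\ell$ of them. Conditional on $\Xi\in\mathcal F$, with probability at least $1/2$, the union of $\Xi$ with each of them is in $\mathcal F$. In that case $\Xi\cup E'\in\mathcal F$, and it contains no other set from the sum (12).

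Hence, conditional on $\Xi\in\mathcal F$, the set $E'$ is the only term of (12) contained in $\Xi$ with probability at least $\kappa^{|E'|}/2$. These events are disjoint, which proves (12).

**Step 3: Many sites are forced.** A value is *allowed* at a site if the corresponding singleton is in $\mathcal F$. A site is *forced* if all its allowed values agree in the first coordinate, or all agree in the second. We show that at least a fraction $M^{-1/2}$ of the sites are forced. Suppose not.

Except with probability $K^{-5}$, a test has fewer than $\ell$ sites. We consider only conflicts that assign one value to each of their sites, all of which lie in the test or equal $0$. Let $J$ be the set of test sites that are forced or belong to such a conflict.

If $|J|<q/4$, the test does not block. To see this, use the values of $\sigma$ on $J\cup\{0\}$. This leaves at least $q^2/4-q$ pairs $(x,y)$ of distinct colors. An unforced site has two allowed values that differ in both coordinates. So it rules out at most two pairs $(x,y)$, and none if only $b_i$ is used. Since $2d<q^2/4-q$, some pair remains. Choose allowed values accordingly. The resulting assignment contains no conflict, so it lies in $\mathcal F$ and extends to a member of $S$.

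If $|J|\ge q/4$, start from $\{0\}$ and repeatedly add a forced test site or the sites of a conflict. Stop once at least $q/4$ sites have been added. Any $r$ given sites all occur in the test with probability at most $((d+1)/N)^r$. We sum this weight over the possible steps.

* Adding a forced site has total weight at most $CM^{-1/2}$.
* Adding $r$ sites by a conflict that meets the current set has total weight at most $C((d+1)/M)^r$. This follows from (12), as there are at most $C$ choices for the part on the current set.
* Adding $r\ge2$ sites by any other conflict has total weight at most $C((d+1)/M)^{r-1}$. Here we choose one element first and then apply (12).

Each step thus has weight at most $C((d+1)/\sqrt M)^r$. There are at most $q$ steps, so
$$\Pr[|J|\ge q/4]\le CM^{-q/8}\le K^{-5}.$$
The blocking probability is then at most $2K^{-5}$, a contradiction.

**Step 4: Union bound.** For each final family, at least a fraction $M^{-1/2}/(4q)$ of the endpoints of sites are therefore forced to one color. Every $\sigma$ that produces this family is constant on them. The probability that no triple lies among them is at most $\exp(-K^{1/2}/C)$. This beats the number $\exp(CK^{1/3}\log^3K)$ of families. ∎

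Now impose uniform triple constraints on $V$ at rate $1-o(1)$, where $|V|\sim n$. Let $S_t$ be the set of members of $S$ that survive until time $t$. Define the *lifetime*
$$T=\min\{\varepsilon n,\ \inf\{t:S_t=\emptyset\}\}.$$
For $K_0\le K\le n^{0.9}$, let $t_K$ be the first time at which $\mathsf b(S_t)\ge K^{-4}$, capped at $\varepsilon n$. Put $R_K=T-t_K\ge0$. Since $\mathsf b(S_t)$ is nondecreasing, Lemma 7.1 and the strong Markov property give
$$\Pr[R_K>2jK\mid\text{the process up to }t_K]\le2^{-j}\qquad(j=1,2,\dots).\tag{13}$$

Suppose we attach one or two new vertices, whose constraints can be met whenever a certain test does not block. Suppose this test is independent of the triples on $V$ and has density at most $C_0$ with respect to the standard test. Before time $t_K$ it blocks with probability at most $C_0K^{-4}$. So, conditional on the triples on $V$,
$$\Pr[\text{the lifetime drops by more than }R_K]\le C_0K^{-4}.\tag{14}$$

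### 7.2 Exponential Concentration of the Lifetime

**Proposition 7.2.** Let $T$ be the lifetime of the set of proper colorings of $G^\theta$. If $\Pr[T=\varepsilon n]\ge e^{-o(n)}$, then $T=\varepsilon n-o(n)$ w.h.p.

*Proof.* Let $n^{-2}\le\lambda\le\lambda_0$, where $\lambda_0>0$ is a small constant depending on $q,d,\theta$. Let $T_v\ge T$ be the lifetime after deleting $v$ with its edges and triples. Put
$$f=e^{\lambda T},\qquad g_v=e^{\lambda T_v},\qquad\mathcal D=\mathbb E(\sqrt{g_v}-\sqrt f)^2.$$

**Step 1: One vertex.** Adding an edge to a partial matching with $k$ edges multiplies its probability under $G^\theta$ by
$$\frac{1-\theta}{\theta(dn-2k-1)}.$$
Except with probability $e^{-n/C_\theta}$, the graph $G^\theta-v$ has at least $\theta dn/2$ unmatched half-edges. Conditional on such a graph, the neighbors of $v$ are therefore contained in a $d$-tuple with density at most $C_\theta$ with respect to the uniform law. Also, $v$ has no edges or triples with conditional probability at least $1/C_\theta$.

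A triple containing $v$ is satisfied if $v$ differs from one other vertex of it. There are $\mathrm{Poisson}(3\varepsilon)$ such triples. Thus (14) applies to $[n]\setminus\{v\}$, with $\pi$ uniform and $C_0=C_\theta$.

Take $K=\lceil\lambda^{-1/3}\rceil$. Since $\lambda K$ is small, (13) gives $\mathbb E[g_vR_K^2]\le CK^2\,\mathbb Eg_v$. Using $(\sqrt{g_v}-\sqrt f)^2\le g_v\min\{1,\lambda(T_v-T)\}^2$, we obtain
$$\mathcal D\le C_\theta(K^{-4}+\lambda^2K^2)\,\mathbb Eg_v+e^{\lambda\varepsilon n-n/C_\theta}\le C_\theta\lambda^{4/3}\,\mathbb Ef.\tag{15}$$

**Step 2: Tensorization.** Generate the configuration model by pairing consecutive positions of a uniform permutation $\varpi$. Each pair of positions carries an independent deletion mark. Put $\bar f=\mathbb E[f\mid\varpi]$, so that
$$\operatorname{Ent}f=\mathbb E\operatorname{Ent}(f\mid\varpi)+\operatorname{Ent}\bar f.$$

Given $\varpi$, group the marks and triples into blocks by their smallest vertex. For $x\le1$ we have $x\log x-x+1\le4(1-\sqrt x)^2$. So (F5) bounds the first term by $4n\mathcal D$.

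A transposition affects at most two edges. Let $f^\circ$ be the value of $f$ with both deleted, and let $\bar f^\circ=\mathbb E[f^\circ\mid\varpi]$. This last quantity is unchanged by the transposition, and $\theta^2\bar f^\circ\le\bar f\le\bar f^\circ$. The second inequality in (F5) and the triangle inequality in $L^2$ give
$$\operatorname{Ent}\bar f\le C_\theta n\,\mathbb E\big(\sqrt{\bar f^\circ}-\sqrt{\bar f}\big)^2\le C_\theta n\,\mathbb E\big(\sqrt{f^\circ}-\sqrt f\big)^2.$$
Delete the two edges one at a time. Deleting an edge increases $f$ by no more than deleting one of its endpoints. Conditioning on the first edge being deleted costs a factor $1/\theta$. So the right side is at most $C_\theta n\mathcal D$.

**Step 3: Integration.** By (15), $\operatorname{Ent}f\le C_\theta n\lambda^{4/3}\mathbb Ef$. Equivalently,
$$\frac{d}{d\lambda}\Big(\frac1\lambda\log\mathbb Ee^{\lambda T}\Big)\le C_\theta n\lambda^{-2/3}.$$
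At $\lambda=n^{-2}$, Hoeffding's lemma bounds the expression in parentheses by $\mathbb ET+1$. For fixed $\lambda\le\lambda_0$, it follows that
$$\varepsilon n-o(n)\le\frac1\lambda\log\mathbb Ee^{\lambda T}\le\mathbb ET+1+C_\theta n\lambda^{1/3}.$$
Letting $\lambda\to0$ gives $\mathbb ET=\varepsilon n-o(n)$. Since $T\le\varepsilon n$, the claim follows. ∎

### 7.3 Proof of Theorem 1.5

Fix $\varepsilon$ from the definition of slack, and a small $\vartheta>0$. Let $G$ be the configuration model on $V\cup U$, where $|V|=n$ and $|U|=u\sim\vartheta n$ is even.

**Step 1: A smaller regular graph.** Expose the edges inside $U$, and call the other half-edges of $U$ *external*. For small $\vartheta$, the graph $G[U]$ is subcritical. So w.h.p. each of its components has at most one cycle. Also, w.h.p. every external degree $0,\dots,d$ occurs, and most vertices have external degree $d$.

Sort $U$ by external degree and split it into consecutive pairs $\{v,v'\}$. The degrees within a pair differ by at most one. Any $k$ pairs span at most $2k$ edges. We can therefore order the pairs so that each has at most four edges to earlier pairs.

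If the smaller degree in a pair is $j\ge1$, couple $j-1$ external half-edges of $v$ with $j-1$ of $v'$. Call the remaining external half-edges *special*. There are at most two at each vertex. Couple the special half-edges with each other arbitrarily.

For each couple of half-edges, join their two partners in $V$ by a *virtual edge*. Together with $G[V]$, this gives a $d$-regular multigraph $H$ on $V$. Conditional on the exposed data, $H$ is a configuration model, and the virtual edges are a uniform sequence of its distinct oriented edges.

**Step 2: Deleting the special edges.** At least $u/4$ virtual edges are special. Let $H^-$ be $H$ without them. With $\theta=\vartheta/(4d)$, we can couple so that w.h.p. $H^-$ is a subgraph of $G^\theta$. By slack and Proposition 7.2, w.h.p. the proper colorings of $H^-$ have lifetime at least $\varepsilon n/2$.

**Step 3: Inserting $U$.** Keep all edges of $H^-$, and keep the triples on $V$. Insert the pairs $\{v,v'\}$ in order, with their edges in $G$ to $V$ and to earlier pairs.

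At each step, the special and earlier neighbors of $v$ and $v'$ form known sets $B,B'$ of size at most six. The other neighbors are the endpoints of at most $d$ newly revealed virtual edges. These are uniform among the unused oriented edges of $H$, and at least half of all edges are unused.

Let $\pi$ be uniform on the oriented edges of $H$. Its marginals are uniform because $H$ is regular. The new neighbors can thus be completed to a test with density at most $2^d$. If the test does not block, we can color $v$ and $v'$. Using distinct colors takes care of a possible edge $vv'$.

By (13) and (14), the lifetime drops by more than $2K^2$ with conditional probability at most $2^dK^{-4}+2^{-K}$. This holds for $K_0\le K\le\sqrt n$. So the expected drop is at most a constant $C$ that does not depend on $\vartheta$.

By Markov's inequality, the lifetime is still positive after all insertions with probability at least $1-C\vartheta/\varepsilon-o(1)$. The final graph contains $G$, so in that case $G$ is $q$-colorable. Since $\vartheta$ is arbitrary, the configuration model is $q$-colorable w.h.p. By (F3), so is $\mathcal G_{n,d}$. ∎

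### 7.4 Proofs of the Main Results

*Proof of Theorem 1.1.* The case $d\ge d_q$ is (F1). Suppose $d<d_q$.

If $\gamma>2$, apply (F2). If $\gamma<0$, then
$$\Sigma_{d,q}(1)\le\log q+\tfrac d2\log(1-1/q)<0,$$
which contradicts $d<d_q$. Otherwise $\Sigma\ge0$ by the definition of $d_q$, and so $\Sigma>0$ by Lemma 3.2. Theorems 1.4 and 1.5 give colorability w.h.p.

Conversely, for $\gamma\in[0,2]$, the inequality $\Sigma>0$ gives colorability and hence $d<d_q$ by (F1). So in this range $d<d_q$ if and only if $\Sigma>0$. Lemma 3.1 now gives the asymptotic formula. ∎

*Proof of Corollary 1.2.* For large $d$, the least $q$ with $d<d_q$ exceeds $q_0$. Apply Theorem 1.1 to $q$ and $q-1$. ∎

## 8 Conclusions and Open Problems

For many colors, the colorable phase of random regular graphs extends past the replica symmetry breaking threshold and ends where survey propagation predicts. Several questions remain.

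* **Few colors.** The prediction concerns every $q\ge3$, and Lemma 3.2 needs no largeness assumption. The overlap bound, the contractions and Lemma 7.1 all use large $q$. We have not computed $q_0$.
* **Fluctuations.** We show only that the planted and null models are within relative entropy $o(n)$. Are they contiguous?
* **Zeros and counting.** Our proof is not algorithmic. How are the zeros of the partition function distributed for $d_{\rm RSB}(q)<d<d_q$, and how well can the colorings be counted there?

## Appendix A: Doubly Stochastic Overlaps

**Lemma A.1.** Let $X$ be a doubly stochastic $q\times q$ matrix with no entry in $(\omega,1-\omega)$ and with $F(X)\ge\gamma-1/2$. Then either $\sum(X_{ab}-1/q)^2\le\omega$, or every row has an entry at least $1-\omega$.

*Proof.* Call entries at least $1-\omega$ *large* and the others *small*. Suppose there are $k$ large entries. Their rows and columns are *matched*, and the other $r=q-k$ rows and columns are *fresh*. Assume $r\ge1$.

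In a matched column $b$, write the large entry as $1-y_b$. Put $y=\sum_by_b$.

**Case 1: $r\le q^{0.9}$.** Factor $1-1/q$ out of the logarithm in $F$ and use (2). This gives
$$F(X)\le\frac\gamma2+o_q(1)+\sum_{a,b}X_{ab}\log\frac1{X_{ab}}-L\sum_b\Big(1-\sum_aX_{ab}^2\Big).$$
The last bracket is at least $2y_b(1-y_b)$ in a matched column and at least $1-\omega$ in a fresh one.

Put $\lambda_b=2L(1-y_b)-1$ for matched columns and $\lambda_b=1.9L$ for fresh ones. The subtracted term is then at least
$$\sum_{\text{small}}\lambda_bX_{ab}+y-0.91Lr.$$
Let $\Lambda=\sum_be^{-\lambda_b}$. Since $q^{2y_b}\le1+q^{1/3}y_b$, we have $q\Lambda\le4+y$. Since $y_b\le\omega$, we also have $\Lambda\le q^{-0.99}$.

By Gibbs' inequality, the entropy of a row minus its sum of $\lambda_bX_{ab}$ over small entries is at most $\log\Lambda$ for a fresh row. It is at most $\log(1+\Lambda)\le\Lambda$ for a matched row. Hence
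$$F(X)\le2+(4+y)-0.99Lr-y+0.91Lr<-1,$$
a contradiction.

**Case 2: $r>q^{0.9}$.** Put $L'=L(1+3/q)$ and $g(x)=x\log(qx)-L'x^2$. Factoring out $(1-1/q)^2$ gives
$$F(X)\le\gamma+o_q(1)-\Psi,\qquad\Psi=L'+\sum_{a,b}g(X_{ab}).$$
So $\Psi\le1/2+o_q(1)$.

The ratio $(x\log(rx)-x+1/r)/(x-1/r)^2$ is nonincreasing in $x$, and it is at least $0.8L/\omega$ at $x=\omega$. Thus, on $[0,\omega]$,
$$g(x)\ge g(1/r)+g'(1/r)(x-1/r)+\frac L{2\omega}(x-1/r)^2.\tag{16}$$
If $k=0$, summing (16) gives $\Psi\ge\frac L{2\omega}\sum(X_{ab}-1/q)^2$. This is the first alternative.

Suppose $k\ge1$. Let $y'\le2y$ be the mass of the small entries in matched rows or columns. We bound three groups of entries.

* The large entries contribute at least $0.9Ly-4Lk/q$ to $\sum g$.
* There are at most $2kq$ small entries in matched rows or columns. Since $x\log(qx)\ge-0.3Lx-q^{-1.3}$, they contribute at least $-0.31Ly'-2kq^{-0.3}$.
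* The fresh $r\times r$ block has mass at least $r-y'$, and $0\le g'(1/r)\le0.11L$. By (16), it contributes at least $r\log(q/r)-L'-0.11Ly'$.

Since $\log(q/r)\ge k/q$, adding these bounds gives
$$\Psi\ge\frac{rk}q-3kq^{-0.3}\ge(1-o_q(1))\frac{rk}q\ge1-o_q(1).$$
This is a contradiction. ∎

## References

[ACG22] P. Ayre, A. Coja-Oghlan, C. Greenhill. Lower bounds on the chromatic number of random graphs. *Combinatorica* 42, 2022.

[AM04] D. Achlioptas, C. Moore. The chromatic number of random regular graphs. *RANDOM*, 2004.

[AN05] D. Achlioptas, A. Naor. The two possible values of the chromatic number of a random graph. *Ann. Math.* 162, 2005.

[AV26] D. Achlioptas, F. Vorobyev. The random $k$-SAT threshold is at most the survey propagation prediction. arXiv:2611.40512, 2026.

[BLM13] S. Boucheron, G. Lugosi, P. Massart. *Concentration Inequalities*. Oxford University Press, 2013.

[Bol80] B. Bollobás. A probabilistic proof of an asymptotic formula for the number of labelled regular graphs. *European J. Combin.* 1, 1980.

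[BT06] S. Bobkov, P. Tetali. Modified logarithmic Sobolev inequalities in discrete settings. *J. Theoret. Probab.* 19, 2006.

[Car26] G. Carenini. A polynomial scaling window for random $k$-SAT and a proof of the satisfiability conjecture. ECCC TR26-229, 2026.

[CEH16] A. Coja-Oghlan, C. Efthymiou, S. Hetterich. On the chromatic number of random regular graphs. *J. Combin. Theory Ser. B* 116, 2016.

[CKPZ18] A. Coja-Oghlan, F. Krzakala, W. Perkins, L. Zdeborová. Information-theoretic thresholds from the cavity method. *Adv. Math.* 333, 2018.

[CP19] A. Coja-Oghlan, W. Perkins. Spin systems on Bethe lattices. *Commun. Math. Phys.* 372, 2019.

[CS24] M. Campos, W. Samotij. Towards an optimal hypergraph container lemma. arXiv:2408.06617, 2024.

[CV16] A. Coja-Oghlan, D. Vilenchik. The chromatic number of random graphs for most average degrees. *Int. Math. Res. Not.*, 2016.

[CWZ26] Z. Chen, C. Wang, X. Zhang. Zero-freeness for random regular graphs up to the replica symmetry breaking threshold. arXiv:2610.40510, 2026.

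[DSS16a] J. Ding, A. Sly, N. Sun. Satisfiability threshold for random regular NAE-SAT. *Commun. Math. Phys.* 341, 2016.

[DSS16b] J. Ding, A. Sly, N. Sun. Maximum independent sets on random regular graphs. *Acta Math.* 217, 2016.

[DSS22] J. Ding, A. Sly, N. Sun. Proof of the satisfiability conjecture for large $k$. *Ann. Math.* 196, 2022.

[FŁ92] A. Frieze, T. Łuczak. On the independence and chromatic numbers of random regular graphs. *J. Combin. Theory Ser. B* 54, 1992.

[GQ03] F. Gao, J. Quastel. Exponential decay of entropy in the random transposition and Bernoulli–Laplace models. *Ann. Appl. Probab.* 13, 2003.

[KPW04] F. Krzakala, A. Pagnani, M. Weigt. Threshold values, stability analysis, and high-$q$ asymptotics for the coloring problem on random graphs. *Phys. Rev. E* 70, 2004.

[KPW10] G. Kemkes, X. Pérez-Giménez, N. Wormald. On the chromatic number of random $d$-regular graphs. *Adv. Math.* 223, 2010.

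[MM06] M. Mézard, A. Montanari. Reconstruction on trees and spin glass transition. *J. Stat. Phys.* 124, 2006.

[Ope26] OpenAI. A limiting satisfiability threshold for every fixed clause size. Preprint, 2026.

[Pan26] D. Panchenko. The Mézard–Parisi formula. arXiv:2610.39545, 2026.

[ZK07] L. Zdeborová, F. Krzakala. Phase transitions in the coloring of random graphs. *Phys. Rev. E* 76, 2007.
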